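# Stochastic population growth on the line: the critical point and critical behavior under multiplicative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a population that diffuses on the real line, competes locally, and has a growth rate that fluctuates independently at different places and times. Its density solves
$$\partial_tu=\tfrac12\partial_x^2u+u(a-u^p)+u\xi,$$
where $\xi$ is space-time white noise and $p\ge1$. This equation defines the multiplicative noise universality class, whose phase transition was predicted by Grinstein, Muñoz and Tu in 1996–97.

We prove that the fate of the population is decided by $r=a-\frac1{24}$, the Lyapunov exponent of the linearized equation. If $r\le0$, the population dies out locally. If $r>0$, every nonzero solution converges to the same positive stationary solution.

We then describe the transition. As $r\downarrow0$, the mean of the stationary log-density is of exact order $-r^{-1/2}$. At $r=0$, for a constant initial density, the mean log-density is of exact order $-t^{1/3}$. The mean stationary density lies between $r^{2+o(1)}$ and $r^{1+\varepsilon_1}$ for some $\varepsilon_1>0$. The transition is therefore continuous, and its density exponent is strictly larger than that of a well-mixed population.

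**Contents.** 1. Introduction. 2. Model and Results. 3. Theoretical Examples. 4. Discussion and Generalizations. References. Appendix A. Preliminary estimates. Appendix B. The case $r>0$. Appendix C. The case $r\le0$. Appendix D. The critical regime.

## 1. Introduction

Environmental fluctuations lower the long-term growth rate of a population. Dispersal offsets part of this loss, because a lineage spread over many places does not meet the same bad conditions everywhere. Competition, in turn, limits what can be gained from unusually good conditions. We ask where these effects balance in an unbounded habitat, and what the population looks like near that point.

For one well-mixed patch the answer is classical. Consider
$$dU=U(a-U^p)\,dt+\sigma U\,dW,\tag{1.1}$$
with stochastic growth rate $r=a-\sigma^2/2$.

- If $r\le0$, then $U(t)\to0$ in probability.
- If $r>0$, there is a unique stationary law on $(0,\infty)$. Its mean is of order $r$ as $r\downarrow0$.

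Hening, Nguyen and Yin (2018) treated finitely many patches coupled by dispersal, for $r\ne0$. They split the population into its total size and its spatial proportions, and averaged the per-capita growth rate over the stationary proportions of the linearized system. When this average is positive, the logarithm of a small population drifts upward over one long time step. This yields a Lyapunov function for a skeleton chain. Their argument uses the compactness of the space of proportions, which is lost in an unbounded habitat.

The model on the line has a long history in physics. It describes nonequilibrium wetting (Hinrichsen et al. 1997; Barato 2010) and the synchronization of extended chaotic systems (Ahlers and Pikovsky 2002). The field $\ln u$ is a Kardar–Parisi–Zhang (KPZ) interface held below a soft wall. From this picture Grinstein, Muñoz and Tu (1996), Tu, Grinstein and Muñoz (1997) and Muñoz and Hwa (1998) developed a scaling theory with the following predictions.

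- **(P1)** There is a continuous transition, located where the free interface has zero velocity.
- **(P2)** At distance $r$ from the transition, the depth of the interface grows like $t^{1/3}$ until a time of order $r^{-3/2}$. It then saturates at order $r^{-1/2}$.
- **(P3)** The mean density vanishes like $r^\beta$, with $\beta>1$.

The closest rigorous results known to us concern bounded habitats or branching models. On a circle, Khoshnevisan, Kim, Mueller and Shiu (2023) proved persistence for weak noise and extinction for strong noise. Földes and Stacy (2026) obtained Lyapunov exponent criteria for persistence of stochastic PDEs on bounded domains. For branching random walks in a space-time random environment, Comets and Yoshida (2011) related survival to a polymer free energy, and Garet and Marchand (2013) proved extinction at criticality. Chen, Ren and Zhao (2026) studied persistence and local extinction of superprocesses in spatially correlated environments. We know of no proof of (P1) for the equation on the line, and of no rigorous result on its critical exponents.

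We prove (P1) and (P2). We also prove the inequality in (P3), together with the upper bound $\beta\le2$. We do not prove that the limit defining $\beta$ exists.

The method adapts the two steps of Hening, Nguyen and Yin. We run their skeleton argument with a time step of order $r^{-3/2}$. We replace their stationary proportions by the limiting shape of the linearized population as seen from its peak. The facts we need about the linear equation come from the KPZ literature and are listed in Appendix A.

Section 2 states the results, Section 3 gives examples, and Section 4 discusses what remains open. Appendix A collects preliminary estimates. Persistence is proved in Appendix B, extinction in Appendix C, and the critical estimates in Appendix D.

## 2. Model and Results

Let $u(t,x)$ be the population density at time $t$ and location $x\in\mathbb R$. Let $\xi$ be space-time white noise on $\mathbb R^2$. We consider the Itô equation
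$$\partial_tu=\tfrac12\partial_x^2u+u(a-u^p)+u\xi,\qquad u(0,\cdot)=f.\tag{2.1}$$
Here $a\in\mathbb R$ is the mean per-capita growth rate at low density, and $u^p$ is the per-capita loss due to competition.

**Assumption 2.1.** We have $p\ge1$. The initial density belongs to the set $E$ of nonnegative continuous functions of at most polynomial growth.

We give $E$ the topology of locally uniform convergence. Dropping the competition term gives
$$\partial_t\mathcal U=\tfrac12\partial_x^2\mathcal U+a\,\mathcal U+\mathcal U\xi,\qquad\mathcal U(0,\cdot)=1.$$
The stochastic growth rate is
$$r:=\lim_{t\to\infty}\frac{\mathbb E\ln\mathcal U(t,x)}t=a-\frac1{24}.\tag{2.2}$$
The constant $1/24$ goes back to Bertini and Giacomin (1997); see also Amir, Corwin and Quastel (2011).

Throughout, $R$ is a two-sided three-dimensional Bessel process independent of $\xi$. This means that $(R(x))_{x\ge0}$ and $(R(-x))_{x\ge0}$ are independent Bessel(3) processes started at $0$.

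**Theorem 2.1.** *Suppose that $r>0$. Equation (2.1) has a strictly positive solution $\bar u$, stationary in space and time, such that for every $f\in E\setminus\{0\}$ and $L>0$,*
$$\lim_{t\to\infty}\mathbb E\sup_{|x|\le L}|u(t,x)-\bar u(t,x)|=0.\tag{2.3}$$
*The law of $\bar u(0,\cdot)$ is the only invariant probability measure on $E\setminus\{0\}$. Moreover,*
$$\mathbb E\left[\frac{\int\bar u(0,x)^{1+p}e^{-R(x)}\,dx}{\int\bar u(0,x)e^{-R(x)}\,dx}\right]=r.\tag{2.4}$$

**Biological interpretation of Theorem 2.1.** *When $r>0$, any founding population becomes established at every location, and its initial state is forgotten. By (2.4), competition exactly cancels the stochastic growth rate once individuals are weighted by their reproductive value, which here has the profile $e^{-R}$.*

**Theorem 2.2.** *Suppose that $r\le0$. For every $L>0$,*
$$\lim_{t\to\infty}\ \sup_{f\in E}\ \mathbb E\sup_{|x|\le L}u(t,x)=0.$$
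*For each $f\ne0$ and $x\in\mathbb R$, the random variables $t^{-1/3}(\ln u(t,x)-rt)$, $t\ge3$, form a tight family.*

**Biological interpretation of Theorem 2.2.** *When $r\le0$, the population disappears from every bounded region, even if it initially fills the whole line. For $r<0$ it does so at the exponential rate $r$.*

### 2.1. Critical behavior

For $r\ge0$ put
$$\tau:=\min\{t,r^{-3/2}\},$$
with $\tau=t$ when $r=0$.

**Theorem 2.3.** *Let $f\equiv1$ and $0\le r\le\frac12$. There are $c,C,\varepsilon_0>0$, depending only on $p$, with the following property. For every $\varepsilon>0$ there is $\tau_0=\tau_0(\varepsilon,p)$ such that, whenever $\tau\ge\tau_0$,*
$$c\,\tau^{1/3}\le-\mathbb E\ln u(t,x)\le C\tau^{1/3}\tag{2.5}$$
*and*
$$\tau^{-4/3-\varepsilon}\le\mathbb E\,u(t,x)\le\tau^{-2/3-\varepsilon_0}.\tag{2.6}$$

**Corollary 2.1.** *Let $\varepsilon_1=3\varepsilon_0/2$. For every $\varepsilon>0$ and all sufficiently small $r>0$,*
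$$c\,r^{-1/2}\le-\mathbb E\ln\bar u(0,0)\le Cr^{-1/2},\qquad r^{2+\varepsilon}\le\mathbb E\,\bar u(0,0)\le r^{1+\varepsilon_1}.$$

*Proof.* Let $t\to\infty$ in Theorem 2.3 and use (2.3). The logarithms are uniformly integrable by Lemma A.3 and (B.3). ∎

**Remark 2.1.** Simulations give $\beta\approx1.78$, and a decay of the mean density close to $t^{-1.18}$ at $r=0$ (Kissinger et al. 2005). Both values lie within our bounds.

**Biological interpretation of Theorem 2.3.** *Near the threshold, the geometric mean of the density is exponentially small in $r^{-1/2}$, while the arithmetic mean is a power of $r$. For a time of order $r^{-3/2}$, a barely persistent population declines at the same order as a critical one.*

## 3. Theoretical Examples

**Example 3.1.** Let $D,b,\sigma>0$ and consider
$$\partial_tu=D\,\partial_x^2u+u(a-bu^p)+\sigma u\xi.$$
Measure time in units of $2D/\sigma^4$ and space in units of $2D/\sigma^2$, and multiply $u$ by a constant. The equation becomes (2.1) with $2Da/\sigma^4$ in place of $a$. Hence the population persists if and only if
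$$a>\frac{\sigma^4}{48D}.$$
For $D=a=b=1$, the Fisher–KPP equation ($p=1$) and the Allen–Cahn equation ($p=2$) both have critical noise strength $48^{1/4}$.

**Biological interpretation.** *If $a>0$, sufficiently fast dispersal always rescues the population. The dispersal rate required does not depend on the strength of competition.*

**Example 3.2.** For $r>0$, the stationary density of (1.1) is proportional to $u^{2r/\sigma^2-1}\exp(-2u^p/(p\sigma^2))$. It satisfies $\mathbb EU^p=r$, which is the one-patch form of (2.4). As $r\downarrow0$, we have $\mathbb EU\asymp r$ and $-\mathbb E\ln U\sim\sigma^2/(2r)$. Corollary 2.1 shows that both exponents change on the line.

## 4. Discussion and Generalizations

The sign of the Lyapunov exponent decides persistence on the line, as it does for finitely many patches. The behavior near the threshold is set by the fluctuations around that exponent. Over a time $T$ the log-density gains $rT$ and fluctuates by $T^{1/3}$. These are comparable when $T\asymp r^{-3/2}$.

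The inequality $\beta>1$ has a geometric cause. A crowded location is accompanied by nearly empty intervals on a positive fraction of all length scales. Each such interval multiplies the expected weight of that location in (2.4) by a constant larger than one. A mean density much smaller than $r$ is therefore enough to balance growth.

Several questions remain. We have not established the existence or the value of $\beta$. We have also not proved that correlations decay on the predicted scales $r^{-1}$ in space and $r^{-3/2}$ in time. On higher-dimensional lattices, our approach would need fluctuation estimates for the linear equation that are not available when the noise is strong.

## Appendix A. Preliminary estimates

We write $\|\cdot\|_k$ for the $L^k(\mathbb P)$ norm, $\langle f,g\rangle=\int fg$, and $q_t$ for the heat kernel. The noise up to time $t$ generates $\mathcal F_t$. Constants $c,C$ may change from line to line and are uniform over bounded ranges of $r$.

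Let $Z(s,y;t,x)$, $s<t$, be the Green's function of $\partial_tZ=\frac12\partial_x^2Z+\frac1{24}Z+Z\xi$. Put
$$Z_{s,t}f(x)=\int Z(s,y;t,x)f(y)\,dy,\qquad M(t,x)=Z_{0,t}1(x),$$
$$\mu(t)=\mathbb E\ln M(t,0),\qquad\rho_t(y)=\frac{Z(0,y;t,0)}{M(t,0)}.$$
We use the following known results.

**(Z1)** (Alberts et al. 2014, 2022.) Almost surely, $Z$ is continuous, strictly positive, and satisfies the Chapman–Kolmogorov equation. Products of $Z$ are the finite-dimensional densities of finite measures on continuous paths, called polymer measures. The kernel $Z_{s,t}$ depends only on the noise in $(s,t]$ and has mean $e^{(t-s)/24}q_{t-s}(x-y)$.

The law of $Z$ is invariant under translations, reflection and time reversal. By shear invariance, $Z(0,y;t,x)$ has the law of $e^{-(x-y)^2/2t}Z(0,0;t,0)$. Likewise, the process $x\mapsto Z_{0,t}[e^{\theta\,\cdot}](x)$ has the law of $x\mapsto e^{\theta x+\theta^2t/2}M(t,x)$.

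**(Z2)** (Alberts et al. 2022; Foondun and Khoshnevisan 2009.) There are a constant $k_0$ and a random variable $\Lambda\ge1$ with all moments finite such that, for $0\le s<t\le2$,
$$\left(\frac{Z(s,y;t,x)}{q_{t-s}(x-y)}\right)^{\pm1}\le\Lambda(1+|x|+|y|)^{k_0}.$$
Also, $\|M(t,0)\|_k\le Ce^{Ck^2t}$ for $k\ge2$ and $t>0$.

**(K1)** (Corwin and Ghosal 2020a,b.) For every $\alpha>0$,
$$\sup_{t\ge1}\mathbb E\left[e^{\alpha t^{-1/3}|\ln Z(0,0;t,0)|}+e^{\alpha t^{-1/3}|\ln M(t,0)|}\right]<\infty.$$
For large $t$ this follows from their tail bounds $Ce^{-cs^{3/2}}$. For bounded $t$ it follows from (Z2).

**(K2)** (Quastel and Sarkar 2023; Virág 2020.) The process $x\mapsto t^{-1/3}\ln M(t,t^{2/3}x)$ converges in law, locally uniformly, to a continuous process, namely a rescaled Airy$_1$ process. Its marginal is a positive multiple of a GOE Tracy–Widom variable, which has negative mean and support $\mathbb R$.

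**(K3)** (Das and Zhu 2024.) The density $\rho_t$ has a unique mode almost surely. After centering at the mode, it converges in law, locally uniformly, to $e^{-R}/\int e^{-R}$.

By the stochastic Fubini theorem, the mild form of (2.1) started at time $s$ can be written as
$$u(t)=Z_{s,t}f+\int_s^tZ_{\sigma,t}\big(ru-u^{1+p}\big)(\sigma)\,d\sigma.\tag{A.1}$$
We treat (A.1) pathwise, among functions of polynomial growth in $x$, locally uniformly in time. By (Z2), the operators $Z_{s,t}$ preserve this class.

For $V$ in this class and bounded below, let $Z^V(s,y;t,x)$ be the integral of $\exp(-\int_s^tV(\sigma,X_\sigma)\,d\sigma)$ against the polymer measure of total mass $Z(s,y;t,x)$. This kernel is strictly positive and decreasing in $V$.

**Lemma A.1.** *Let $w,F,V$ have polynomial growth, with $V$ bounded below. If*
$$w(t)=Z_{s,t}w(s)+\int_s^tZ_{\sigma,t}(F-Vw)(\sigma)\,d\sigma,$$
*then $w(t)=Z^V_{s,t}w(s)+\int_s^tZ^V_{\sigma,t}F(\sigma)\,d\sigma$.*

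*Proof.* Along each path, $1-e^{-\int_s^tV}=\int_s^tV(\sigma)e^{-\int_\sigma^tV}d\sigma$. Hence
$$Z_{s,t}-Z^V_{s,t}=\int_s^tZ^V_{\sigma,t}V(\sigma)Z_{s,\sigma}\,d\sigma.$$
Substitute the equation for $w$ into $\int_s^tZ^V_{\sigma,t}(Vw)\,d\sigma$. By Fubini's theorem, this integral equals $w(t)-Z^V_{s,t}w(s)-\int_s^tZ^V_{\sigma,t}(F-Vw)\,d\sigma$. Rearranging gives the claim. ∎

**Lemma A.2.** *For every measurable $f\ge0$ of polynomial growth, (A.1) has a unique nonnegative solution $S_{s,t}f$, continuous for $t>s$. Let $u(t)=S_{0,t}f$ and $v(t)=S_{0,t}g$.*

*(a) We have $u(t)=e^{rt}Z^{u^p}_{0,t}f\le e^{rt}Z_{0,t}f$.*

*(b) We have $u(t)-v(t)=e^{rt}Z^V_{0,t}(f-g)$, where $V=(u^{1+p}-v^{1+p})/(u-v)\ge0$, extended by continuity. In particular, $S_{0,t}$ preserves order.*

*(c) Suppose that $f$ is $\mathcal F_0$-measurable, $g$ is deterministic, and $\mathbb Ef\le g$. Then $\mathbb Eu(t,x)\le\mathbb Ev(t,x)$.*

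*(d) If $f,g$ are $\mathcal F_0$-measurable and $k\ge1$, then*
$$\Big\|\sup_{[1,2]\times[j,j+1]}|u-v|\Big\|_k\le C_k\int e^{-|y-j|}\|f(y)-g(y)\|_k\,dy.$$

*Proof.* Parts (a) and (b), and hence uniqueness, follow from Lemma A.1.

For existence, replace $u^{1+p}$ by the Lipschitz function $u(|u|\wedge n)^p$. Picard iteration converges, since its $k$th increment is at most $(C_nt)^kZ_{0,t}f/k!$. By Lemma A.1 the solutions are nonnegative and decrease in $n$. Their limit solves (A.1), and is continuous by (Z1) and (Z2).

For (c), apply Lemma A.1 and the inequality $u^{1+p}-v^{1+p}\ge(1+p)v^p(u-v)$. This gives
$$u(t)-v(t)\le e^{rt}Z_{0,t}^{(1+p)v^p}(f-g),$$
and the kernel is independent of $f$.

For (d), use $|u-v|\le e^{rt}Z_{0,t}|f-g|$, then (Z2) translated to $j$, independence and Minkowski's inequality. ∎

**Lemma A.3.** *There is $K_0\ge1$ such that $\mathbb ES_{0,t}f(x)\le K_0$ for all $f$, $x$ and $t\ge1$. For $f\equiv1$,*
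$$\sup_{t\ge0}\|u(t,0)\|_k\le Ck^2,\qquad k\ge2.$$
*If in addition $a\le1$, then $m(t):=\mathbb Eu(t,0)$ is nonincreasing and $a\,m(t)\le\mathbb Eu(t,0)^{1+p}$.*

*Proof.* For any constant initial condition, taking expectations in (A.1) gives
$$m'=am-\mathbb Eu^{1+p}\le am-m^{1+p}.$$
Thus $m(t)\le K_0$ for $t\ge1$, whatever the constant. By Lemma A.2(b), $S_{0,t}(f\wedge N)\uparrow S_{0,t}f$ as $N\to\infty$. This proves the first claim.

For $\lambda>0$ we have $u^{1+p}\ge\lambda u-\lambda^{1+1/p}$. So for $f\equiv1$, Lemma A.1 gives
$$u(t)\le e^{(r-\lambda)t}Z_{0,t}1+\lambda^{1+1/p}\int_0^te^{(r-\lambda)(t-s)}Z_{s,t}1\,ds.$$
Take $\lambda$ to be a large multiple of $k^2$ and apply (Z2).

If $a\le1$ and $m(0)=1$, the differential inequality gives $m\le1$. Lemma A.2(c), applied at time $s$, gives $m(s+t)\le m(t)$. The last claim is the inequality $m'\le0$. ∎

Let $I=[0,1]$ and define
$$v_*(T)=\min_{x\in I}Z_{0,T}\mathbf 1_I(x),\qquad v^*(T)=\sup_{0<t\le T,\ x\in\mathbb R}Z_{0,t}\mathbf 1_I(x).$$

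**Lemma A.4.** *For every $\alpha>0$ and $T\ge2$, with $\gamma=\alpha T^{-1/3}$,*
$$\mathbb E\,v_*(T)^{-\gamma}+\mathbb E\,v^*(T)^\gamma\le C_\alpha.\tag{A.2}$$
*Moreover,*
$$\mathbb E\sup_{0<t\le T}\big(-\ln v_*(t)\big)_+\le CT^{1/3}.\tag{A.3}$$

*Proof.* By the Chapman–Kolmogorov equation,
$$v_*(T)\ge\iint_{I\times I}Z(0,y;T-1,z)\,dy\,dz\cdot\min_{z,x\in I}Z(T-1,z;T,x).$$
The two factors are independent. Jensen's inequality, shear invariance and (K1) bound the negative moment of the first. The second is handled by (Z2).

To bound $v^*$, let $N_n=\int Z_{0,n}\mathbf 1_I$ and $n_1=\lceil T\rceil$. By time reversal, $\int Z(n,y;n_1,x)\,dx$ has the law of $M(n_1-n,0)$. Jensen's inequality and (K1) therefore give
$$\mathbb E[\ln N_{n_1}\mid\mathcal F_n]\ge\ln N_n-CT^{1/3},\qquad0\le n\le n_1.$$
Hence $N_n^\gamma\le C_\alpha\mathbb E[N_{n_1}^\gamma\mid\mathcal F_n]$, and Doob's inequality yields
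$$\mathbb E\max_{n\le n_1}N_n^{2\gamma}\le C_\alpha\mathbb EN_{n_1}^{2\gamma}.$$
The right side is bounded by (K1) and (Z2), because
$$N_{n_1}\min_{y\in I}Z(-1,0;0,y)\le\int Z(-1,0;n_1,x)\,dx.$$

Now let $\Theta_n(y)$ be the supremum of $Z(n,y;t,x)$ over $t\in[n+1,n+2]$ and $x\in\mathbb R$. Let $\bar\Theta_n$ be its average against the density $Z_{0,n}\mathbf 1_I/N_n$. Independence, translation invariance and (Z2) give $\|\bar\Theta_n\|_k\le C_k$. Furthermore,
$$v^*(T)\le C\Lambda+\max_{n\le n_1}N_n\sum_{n\le n_1}\bar\Theta_n.$$
Since $T^\gamma\le C_\alpha$, the Cauchy–Schwarz inequality completes the proof of (A.2).

For (A.3), define $v_*$ in the same way on an arbitrary time interval. It is supermultiplicative under concatenation. Split $[0,t]$ into dyadic intervals, at most one of each length $2^j$ with $j\ge1$, and a final interval of length less than $2$.

By (A.2), the expected maximum of $(-\ln v_*)_+$ over the dyadic intervals of length $2^j$ in $[0,T]$ is at most $2^{j/3}\ln(1+CT2^{-j})$. The sum over $2^j\le T$ is at most $CT^{1/3}$. By (Z2), the final intervals contribute at most $C\ln T$. ∎

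## Appendix B. The case $r>0$

We begin with the skeleton estimate. As in Hening and Nguyen (2018), the Lyapunov function is a small negative power. Let $Y(t)=\min_{x\in I}u(t,x)$.

**Proposition B.1.** *For every $r\in\mathbb R$ and $T\ge2$,*
$$Y(T)\ge e^{rT-1}v_*(T)\min\left\{Y(0),\frac{T^{-1/p}e^{-r_+T}}{v^*(T)}\right\}.\tag{B.1}$$
*There is $C_1\ge1$ such that, for all $r\ge0$ and $T\ge2$, with $\gamma=T^{-1/3}$,*
$$\mathbb E\big[Y(t+T)^{-\gamma}\mid\mathcal F_t\big]\le C_1e^{-rT^{2/3}}Y(t)^{-\gamma}+C_1.\tag{B.2}$$

*Proof.* Let $b$ be the minimum in (B.1), and put $w(t)=S_{0,t}(b\mathbf 1_I)\le u(t)$. The construction is pathwise, so $b$ may depend on the noise. By Lemma A.2(a), $w^p\le1/T$ on $[0,T]\times\mathbb R$. The same lemma then gives $w(T)\ge e^{rT-1}bZ_{0,T}\mathbf 1_I$, which proves (B.1).

To obtain (B.2), start at time $t$, raise (B.1) to the power $-\gamma$, and apply (A.2). ∎

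Put $T_r=\max\{2,(\ln(2C_1)/r)^{3/2}\}$, with $T_0=\infty$. For $T\ge T_r$, the coefficient of $Y(t)^{-\gamma}$ in (B.2) is at most $\frac12$. If $2\le t\le2T_r$, use a single step of length $t$. Otherwise write $t=nT$ with $T\in[T_r,2T_r]$ and iterate. For $f\equiv1$ we obtain
$$\mathbb E\,u(t,x)^{-\gamma}\le3C_1\quad\text{for }t\ge2,\quad0<\gamma\le(t\wedge2T_r)^{-1/3}.\tag{B.3}$$

For any $f\in E\setminus\{0\}$, the function $u(1,\cdot)$ is continuous and strictly positive. Start the iteration at time $1$, on the interval $[y,y+1]$, and use Markov's inequality conditionally on $\mathcal F_1$. For $r>0$ this gives
$$\limsup_{t\to\infty}\mathbb P\{u(t,y)<\delta\}\le2C_1\delta^{(2T_r)^{-1/3}},\qquad y\in\mathbb R,\quad0<\delta\le1.\tag{B.4}$$

The next lemma holds for either sign of $r$.

**Lemma B.1.** *Let $U_s(t,x)=\sup_NS_{s,t}N(x)$, where $N$ ranges over positive constants. As $s\downarrow-\infty$, $U_s$ decreases to a field $\bar u$ that has a version which is a stationary $E$-valued solution. For every $\delta\in(0,1]$,*
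$$\lim_{t\to\infty}\mathbb ES_{0,t}\delta(x)=\lim_{t\to\infty}\mathbb EU_0(t,x)=\mathbb E\bar u(0,0)=:m_\infty.$$

*Proof.* Every solution started at time $s$ is bounded by $U_s$. Thus $U_s$ decreases as $s$ decreases. Lemma A.3 gives $\mathbb EU_0(t,x)\downarrow m_\infty\le K_0$.

By Lemma A.2(c), applied at time $1$,
$$\mathbb EU_0(t+1,0)\le\mathbb ES_{0,t}K_0(0)\le\mathbb ES_{0,t}(2K_0)(0)\le\mathbb EU_0(t,0).\tag{B.5}$$
Both middle terms therefore tend to $m_\infty$.

Let $v=S_{0,\cdot}(2K_0)$ and $v_\lambda=S_{0,\cdot}(2\lambda K_0)$, where $0<\lambda<1$. Lemma A.2(a),(b) gives $\lambda v\le v_\lambda\le v$. Since $p\ge1$, the potential for $v-v_\lambda$ in Lemma A.2(b) lies between $(1+\lambda)v^p$ and $(1+p)v^p$. Define
$$g_t(\alpha)=\mathbb E\,e^{rt}Z_{0,t}^{(1+\alpha)v^p}(2K_0)(0).$$
Then
$$(1-\lambda)g_t(p)\le\mathbb E(v-v_\lambda)(t,0)\le g_t(\lambda).$$
Taking $\lambda=\frac12$ and using (B.5), we get $g_t(p)\to0$. For any $\lambda$, Hölder's inequality on path space gives
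$$g_t(\lambda)\le g_t(p)^{\lambda/p}g_t(0)^{1-\lambda/p}.$$
This tends to $0$, because $g_t(0)=\mathbb Ev(t,0)\le K_0$. The stated limits follow.

Consequently $S_{s,t}1(x)\to\bar u(t,x)$ in $L^1$ as $s\to-\infty$, uniformly in $x$. By Lemma A.2(d), the convergence also holds in mean for the norm $\sum_j(1+j^2)^{-1}\sup_{[j,j+1]}|\cdot|$. So $\bar u(t,\cdot)$ has a version in $E$. Lemma A.2(b) lets us pass to the limit in the flow property, giving $S_{s,t}\bar u(s)=\bar u(t)$. Stationarity follows from that of $\xi$. ∎

*Proof of Theorem 2.1, apart from (2.4).* The argument is an analogue of the one Harris (1976) gave for additive particle systems, with a linear kernel replacing the dual process.

Fix $\varepsilon>0$, and choose $\delta$ so that the right side of (B.4) is at most $\varepsilon$. Put $V=(S_{s,\cdot}\delta)^p$. By Lemma A.2,
$$u(s+t)\ge S_{s,s+t}\big(u(s)\wedge\delta\big)\ge e^{rt}Z^V_{s,s+t}\big(u(s)\wedge\delta\big).$$
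The last kernel is independent of $u(s)$, and its law does not depend on $s$. Also $e^{rt}Z^V_{s,s+t}\delta=S_{s,s+t}\delta$. Fatou's lemma and (B.4) give
$$\liminf_{s\to\infty}\mathbb Eu(s,x)\ge(1-\varepsilon)\,\mathbb ES_{0,t}\delta(x).$$
Let $t\to\infty$ and then $\varepsilon\to0$. The lower limit is at least $m_\infty$.

Both $u$ and $\bar u$ lie below $U_0$, whose mean tends to $m_\infty$. Hence $\mathbb E|u(s,x)-\bar u(s,x)|\to0$. Lemma A.2(d) and dominated convergence yield (2.3), which implies uniqueness of the invariant measure. Finally, $\bar u(t,\cdot)\ne0$ almost surely by (B.4), so $\bar u$ is strictly positive by Lemma A.2(a). ∎

We now separate total size from spatial proportions. For positive functions $g,\rho$, put
$$Q(g,\rho)=\frac{\langle g^{1+p},\rho\rangle}{\langle g,\rho\rangle}.$$
Fix $T$ and a positive solution $u$. Let $\varphi_s=Z(s,\cdot\,;T,0)$ and $A(s)=\langle u(s),\varphi_s\rangle$, with $A(T)=u(T,0)$. Equation (A.1) and the Chapman–Kolmogorov equation show that $A$ is absolutely continuous, with $A'=rA-\langle u^{1+p},\varphi_s\rangle$. Thus, for $t_1<t_2\le T$,
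$$\int_{t_1}^{t_2}Q(u(s),\varphi_s)\,ds=r(t_2-t_1)+\ln A(t_1)-\ln A(t_2).\tag{B.6}$$
Here $\varphi_s$ is independent of $u(s)$, and its normalization has the law of $\rho_{T-s}$. If the law of $u(s)$ is translation invariant, Jensen's inequality gives
$$\mathbb E\ln u(s,0)\le\mathbb E\ln A(s)-\mu(T-s)\le\ln\mathbb Eu(s,0).\tag{B.7}$$

**Lemma B.2.** *Let $g$ be a positive stationary random field with all moments finite, independent of $\rho_t$ and $R$. Then $Q(g,\rho_t)\to Q(g,e^{-R})$ in law. For $k\ge4$,*
$$\mathbb EQ(g,\rho_t)^2\le\big(\mathbb Eg(0)^{1+kp}\big)^{2/k}\big(\mathbb Eg(0)^{-4/k}\big)^{1/2}.\tag{B.8}$$

*Proof.* By stationarity and independence, centering $\rho_t$ at its mode does not change the law of $Q$. Along any sequence $t\to\infty$, (K3), Skorokhod's theorem and Scheffé's lemma let us assume that the centered densities converge in $L^1(\mathbb R)$ almost surely. The numerator and denominator of $Q$ then converge in $L^1(\mathbb P)$, and the limiting denominator is positive.

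For (B.8), Jensen's inequality gives $Q^k\le\langle g^{1+kp},\rho_t\rangle/\langle g,\rho_t\rangle$. Apply the Cauchy–Schwarz inequality, and then Jensen's inequality to each factor. ∎

*Proof of (2.4).* By Lemma A.3, (B.3) and Fatou's lemma, $\bar u(0,0)$ has all positive moments and some negative moment. Lemma B.2 therefore gives
$$\mathbb EQ(\bar u(0),\rho_t)\to\mathbb EQ(\bar u(0),e^{-R}).$$
Apply (B.6) to $\bar u$ on $[0,T]$. By (B.7) and (K1),
$$\int_0^T\mathbb EQ(\bar u(0),\rho_t)\,dt=rT+O(T^{1/3}).$$
Divide by $T$ and let $T\to\infty$. ∎

## Appendix C. The case $r\le0$

*Proof of Theorem 2.2.* Let $\bar u$ be given by Lemma B.1. The event $\{\bar u(0,\cdot)\ne0\}$ is invariant under spatial translations of the noise, so its probability is $0$ or $1$. Suppose it is $1$. Then $\bar u(0,0)>0$ almost surely, by Lemma A.2(a) and stationarity.

On the other hand, $\bar u(T,0)\le Z_{0,T}\bar u(0)(0)$. Given the noise after time $0$, the right side has mean at most $K_0M(T,0)$. Hence, for every $\delta>0$,
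$$\mathbb P\{\bar u(0,0)>\delta\}\le\mathbb P\{M(T,0)>e^{-T^{1/3}}\}+K_0\delta^{-1}e^{-T^{1/3}}.$$
By (K2), the right side converges as $T\to\infty$ to a number less than $1$ that does not depend on $\delta$. This is a contradiction.

Thus $\bar u=0$ and $\mathbb EU_0(t,x)\to0$. The first assertion follows from Lemma A.2(d) with $g=0$.

Given the noise after time $1$, the mean of $u(t,x)$ is at most $K_0e^{r(t-1)}Z_{1,t}1(x)$. Together with (K1), this gives tightness from above. For tightness from below, apply (B.1) from time $1$, on a unit interval containing $x$, and use (A.2). ∎

## Appendix D. The critical regime

In this appendix $f\equiv1$, $0\le r\le\frac12$, and $\tau$ is large. Note that $r\le\tau^{-2/3}$ and $t\wedge2T_r\le C\tau$.

### D.1. Proof of (2.5)

The upper bound follows from (B.3) and Jensen's inequality.

For the lower bound, (K1) and (K2) give $\mu(T)\le-cT^{1/3}$ for large $T$. If $T\le t$, then $u(t)\le e^{rT}Z_{t-T,t}u(t-T)$ and $m(t-T)\le1$. Conditioning on the noise after time $t-T$ and applying Jensen's inequality, we get
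$$\mathbb E\ln u(t,0)\le rT+\mu(T).$$
Take $T=\delta\tau$. The right side is at most $(\delta-c\delta^{1/3})\tau^{1/3}$, and the coefficient is negative for small fixed $\delta$. ∎

### D.2. The lower bound in (2.6)

Let $t_1=t+1$ and $T=t_1+K\tau$. The integral in (B.6) over $[t_1,T]$ is nonnegative. Since $x-y\ge x_+-y_+$ whenever $x\ge y$, it is at least $(\ln A(t_1))_+-u(T,0)$. Jensen's inequality, (K2) and (B.3) give
$$\mathbb E(\ln A(t_1))_+\ge\mathbb E(\ln M(K\tau,0))_+-\mathbb E(-\ln u(t_1,0))_+\ge c(K\tau)^{1/3}-C\tau^{1/3}.$$
Fix $K$ large enough that the mean of the integral exceeds $\tau^{1/3}$. Then there is $s\in[t_1,T)$ such that
$$\mathbb EQ(g,\rho)\ge K^{-1}\tau^{-2/3},\tag{D.1}$$
where $g=u(s)$ and $\rho$ is an independent copy of $\rho_{T-s}$.

Fix a small $\varepsilon>0$. Put $\theta=\tau^{-1/3}$, $h=\tau^{1/3+\varepsilon}$ and $L=\tau^{2/3+2\varepsilon}$. Outside an event of probability at most $Ce^{-c\tau^\varepsilon}$,
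$$\langle g,\rho\rangle\ge e^{-h},\qquad\langle e^{\theta|\cdot|},\rho\rangle\le e^h,\qquad\langle g^{1+p}e^{\theta|\cdot|},\rho\rangle\le e^{2h}.$$
The first bound follows from (B.3) and Jensen's inequality. For the second, each of $\langle e^{\pm\theta\,\cdot},\rho\rangle$ is $e^{\theta^2(T-s)/2}$ times a ratio of two variables distributed as $M(T-s,0)$. So (K1) applies, or (Z2) if $T-s<1$. The third follows from the second and Markov's inequality, conditionally on $\rho$.

When these bounds hold,
$$Q(g,\rho)\le\sup_{|x|\le L}g(x)^p+e^{3h-\theta L}.$$
On the exceptional event we use (B.8), with $k$ a large multiple of $\tau^{1/3}$. By Lemma A.3 and (B.3), it gives $\mathbb EQ^2\le\tau^C$. Lemma A.2(d) now yields
$$\mathbb EQ(g,\rho)\le CL\,\mathbb Eu(s-1,0)^p+o(\tau^{-1}).$$

Split the last expectation according to whether $u\le\tau^\varepsilon$. Since $p\ge1$ and $s-1\ge t$, Lemma A.3 bounds it by $\tau^{p\varepsilon}m(t)+O(\tau^{-3})$. Comparing with (D.1) gives
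$$m(t)\ge c\,\tau^{-4/3-(2+p)\varepsilon}.$$
As $\varepsilon$ is arbitrary, the bound follows. ∎

### D.3. The upper bound in (2.6)

We first show that nearly empty intervals occur on many scales. We then show that they increase the weight of the origin in $Q$.

**Lemma D.1.** *There are $K\ge1$ and $c_0,\delta_0\in(0,1)$ with the following property. For every large $T$ there is a deterministic continuous function $g$ such that, with probability at least $c_0$, the field $w(t)=Z_{0,t}g$ satisfies both of these bounds:*

- *$w\ge e^{T^{1/3}}$ on the parabolic boundary of $[0,T]\times[-KT^{2/3},KT^{2/3}]$;*
- *$w(T,x)\le e^{-2T^{1/3}}$ for $|x|\le\delta_0T^{2/3}$.*

*Proof.* By (K2), there are $c_0,\delta_0$ such that, with probability at least $3c_0$,
$$M(T,x)\le e^{-4T^{1/3}}\quad\text{for all }|x|\le\delta_0T^{2/3}.$$
With $\theta=T^{-1/3}$, take
$$g(y)=e^{T^{1/3}}\left(1+e^{(K_1-K)T^{1/3}}\big(e^{\theta y}+e^{-\theta y}\big)\right).$$
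Then $g\ge e^{T^{1/3}}$ everywhere, and $g\ge e^{(1+K_1)T^{1/3}}$ for $|y|\ge KT^{2/3}$. By (A.3), we can fix $K_1$, independently of $K$, so that the first bound fails with probability at most $c_0$.

By shear invariance and (K2), the supremum of $T^{-1/3}\ln Z_{0,T}[e^{\pm\theta\,\cdot}](x)$ over $|x|\le T^{2/3}$ is tight. So for $K$ large, the two exponential terms contribute at most $e^{-3T^{1/3}}$ to $w(T,x)$ on this interval, except with probability $c_0$. With probability at least $c_0$, all three events occur, and then $w(T,x)\le2e^{-3T^{1/3}}$ for $|x|\le\delta_0T^{2/3}$. ∎

**Definition D.1.** A power of two $\ell\in[\tau^{1/3},\tau^{2/3}]$ is a *$\delta$-gap scale* of a function $g$ if some interval $H\subset[\ell/2,\ell]$ of length $\delta\ell$ satisfies
$$g(-y)\le e^{-\delta\sqrt\ell}\quad\text{for all }y\in H.$$
Let $\mathcal G(\delta,\eta)$ be the set of positive continuous $g$ that have at least $\frac18\log_2\tau$ such scales and satisfy $g(y)\le\tau^\eta(1+|y|)^\eta$ for all $y$.

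**Lemma D.2.** *There is $\delta\in(0,\frac14]$ such that, for every $\eta\in(0,\frac14]$, all large $\tau$ and all $s\in[\tau/2,\tau]$,*
$$\mathbb P\{u(s)\notin\mathcal G(\delta,\eta)\}\le2\tau^{-2}.$$

*Proof.* By Lemmas A.2(d) and A.3, the suprema of $u$ over unit boxes after time $1$ have uniformly bounded moments of every order. A union bound shows that, except with probability $\tau^{-2}$,
$$u(\sigma,y)\le\tau^\eta(1+|y|)^\eta\quad\text{on }[1,\tau]\times\mathbb R.\tag{D.2}$$

Fix an integer $n$. For each scale $\ell$, divide $[-\ell,-\ell/2]$ into $n$ equal intervals $J$. Put $T=(\ell/4nK)^{3/2}\le\tau/8$ and consider the boxes $[s-T,s]\times J$. All these boxes, over all scales, have disjoint interiors.

To each box attach a white noise that equals $\xi$ inside the box and equals a fresh independent noise outside. Let $w$ be the translated field of Lemma D.1 driven by this noise. Call the box successful if $w$ satisfies both bounds of that lemma. The boxes are successful independently, each with probability at least $c_0$.

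Inside a box, the continuous adapted field $\psi(\sigma,\cdot)=e^{r(\sigma-s+T)}w(\sigma,\cdot)-u(\sigma,\cdot)$ solves
$$\partial_\sigma\psi=\tfrac12\partial_x^2\psi+a\psi+\psi\xi+u^{1+p}.$$
By the comparison principle on an interval, $\psi\ge0$ up to the first time it is negative on the parabolic boundary. Indeed, up to that stopping time it agrees with the solution whose boundary data are the positive parts of those of $\psi$. That solution is nonnegative by the argument of Donati-Martin and Pardoux (1993): approximate the noise by finitely many modes and apply Itô's formula to the squared $L^2$ norm of the negative part, which vanishes on the boundary.

Suppose that (D.2) holds and the box is successful. For large $\tau$ we have $u\le\tau\le e^{T^{1/3}}$ on the box, so $\psi\ge0$ on its parabolic boundary. Since $rT\le T^{1/3}$, it follows that $u(s,\cdot)\le e^{-T^{1/3}}$ on an interval of length $2\delta_0T^{2/3}$ in $J$. Hence $\ell$ is a $\delta$-gap scale with $\delta=\delta_0/(4nK)$.

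There are $N\ge\frac14\log_2\tau$ scales. The probability that at least half of them have no successful box is at most $2^N(1-c_0)^{nN/2}$. This is at most $\tau^{-2}$ for a large fixed $n$, which does not depend on $\eta$. ∎

Define
$$\Psi(g)=\int_{\mathbb R}\mathbb E\left[\Big(\int g(y)e^{R(x)-R(x+y)}\,dy\Big)^{-1}\right]dx,$$
where the expectation is over $R$ only. Translation invariance of $u(s)$ gives
$$\mathbb EQ(u(s),e^{-R})=\mathbb E\big[u(s,0)^{1+p}\,\Psi(u(s))\big].\tag{D.3}$$

**Lemma D.3.** *For each $\delta\in(0,\frac14]$ there is $\kappa\in(0,1)$ such that, for every $\eta\in(0,\frac14]$ and all large $\tau$,*
$$\Psi(g)\ge\tau^{\kappa-3\eta}\quad\text{for all }g\in\mathcal G(\delta,\eta).$$

*Proof.* **Step 1: the Bessel process seen from $x$.** Keep only $x>0$. Under the measure $dx\otimes\mathbb P$, the variable $z=R(x)$ has distribution $2z\,dz$. Given $z$, the two paths leaving $x$ are independent, and:

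- $y\mapsto R(x+y)$ is a Bessel(3) process started at $z$;
- $W(y)=R(x-y)-z$, $y\ge0$, is a Brownian motion from $0$ until it hits $-z$, and afterwards is $-z$ plus a Bessel(3) process from $0$.

This is Williams' time reversal (see Revuz and Yor 1999). To check it, note that the density of $R(x)$ at $z$ is $2z$ times the density at $x$ of the Brownian hitting time of $0$ from $z$, and that both conditioned paths are Bessel bridges.

A Bessel(3) process $X$, from any starting point, satisfies $\mathbb Ee^{-X(y)}\le C(1+y)^{-3/2}$. Hence
$$\mathbb P\left\{\int_0^\infty(1+y)^{1/4}e^{-X(y)}\,dy\le C\right\}\ge\frac12.\tag{D.4}$$
For $z>1$, the right-hand path stays above $z-1$ with probability $1/z$. Conditioned on this, it is $z-1$ plus a Bessel(3) process from $1$. Therefore
$$\Psi(g)\ge\int_1^\infty\mathbb E_z\left[\Big(C\tau^\eta+\int_0^\infty g(-y)e^{-W(y)}\,dy\Big)^{-1}\right]dz.\tag{D.5}$$

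**Step 2: the gain from one gap.** Let $K_2\ge4$ be a constant, chosen below. Select gap scales $\ell_1<\dots<\ell_J$ with $\ell_{j+1}\ge K_2^2\ell_j$ and $J\ge c(K_2)\ln\tau$. Let $H_j$ be the corresponding intervals. Put $\lambda=\ln\tau$, $\ell_0=\lambda^2$ and $B=W-\lambda$. For large $\tau$ we also have $\ell_1\ge K_2^2\ell_0$.

Call a path *admissible up to $y\ge\ell_0$* if:

- $W\ge-1$ on $[0,\ell_0]$ and $B(\ell_0)\in[\lambda,2\lambda]$;
- on $[\ell_0,y]$, we have $B>-\delta\sqrt{\ell_j}$ inside each $H_j$, and $B>0$ elsewhere.

With $W$ an ordinary Brownian motion, set
$$\alpha_j=\mathbb E\Big[B(\ell_j);\ \text{admissible up to }\ell_j,\ \ 0<B(\ell_j)\le K_2\sqrt{\ell_j}\Big].$$
The reflection principle gives $\alpha_0\ge c$.

To compare $\alpha_{j+1}$ with $\alpha_j$, use Brownian scaling to make $\ell_{j+1}=1$. The path $B$ then starts at a time $\sigma\le K_2^{-2}$ from a point $b\in(0,1]$. We count two disjoint families of continuations.

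The first consists of paths that stay positive and end below $K_2$. With $X$ a Bessel(3) process from $b$, they contribute
$$b\,\mathbb P\{X(1-\sigma)\le K_2\}\ge b(1-4K_2^{-2}).$$

For the second family, the path stays positive until time $\frac14$ and is then in $[1,2]$. This has probability at least $c_1b$. From there, it becomes negative inside $H_{j+1}$, remains admissible, and ends in $[1,2]$ with probability at least $c_2=c_2(\delta)$. This bound is uniform in the position of the gap: it suffices to follow a tube of width $\delta/8$ around a curve with Lipschitz constant $C/\delta$.

Neither $c_1$ nor $c_2$ depends on $K_2$. Choose $K_2$ so that $4K_2^{-2}\le c_3:=c_1c_2/2$. Then
$$\alpha_{j+1}\ge(1+c_3)\alpha_j.\tag{D.6}$$

**Step 3: the last gap.** In (D.5), keep only $z\in[\frac14\delta\sqrt{\ell_J},\frac12\delta\sqrt{\ell_J}]$. A path admissible up to $\ell_{J-1}$ has not yet hit $-z$, because $K_2\ge4$. So Step 2 applies up to that time.

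From $B(\ell_{J-1})=b\le K_2\sqrt{\ell_{J-1}}$, the following event has probability at least $c\,b/\sqrt{\ell_J}$, by the same tube estimate and Bessel scaling:

- $B$ stays positive until $H_J$;
- $W$ hits $-z$ during the first half of $H_J$;
- a time $\delta\ell_J/2$ after this hit, $B\ge\sqrt{\ell_J}$, and $B$ stays positive from then on.

Such a path is admissible forever, since its minimum satisfies $B=-z-\lambda>-\delta\sqrt{\ell_J}$. Conditioned on this event, the final part of $B$ is a Bessel(3) process. We also impose the event in (D.4) on that part, at the cost of a factor $\frac12$.

On these paths, $[0,\ell_0]$ contributes at most $C\lambda^2\tau^{2\eta}$ to the inner integral in (D.5). On $[\ell_0,\ell_J]$, the integrand is at most $C\tau^{2\eta-1}$, both inside and outside the gaps. By (D.4), the remaining integral is at most $C\tau^{2\eta-1}$. Thus the denominator in (D.5) is at most $\tau^{3\eta}$ for large $\tau$.

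The paths just described have total probability at least $c\,\alpha_{J-1}/\sqrt{\ell_J}$. Integrating over $z$ and using (D.6), we obtain
$$\Psi(g)\ge c\,\alpha_{J-1}\tau^{-3\eta}\ge c\,(1+c_3)^{J-1}\tau^{-3\eta}.$$
Since $J\ge c\ln\tau$, the lemma follows. ∎

*Proof of the upper bound in (2.6).* Apply (B.6) on $[0,\tau]$ with $T>\tau$. Here $A(0)=M(T,0)$. By (B.7) and (B.3),
$$\int_0^\tau\mathbb EQ(u(s),\varphi_s)\,ds\le C\tau^{1/3}+\mu(T)-\mu(T-\tau).$$
Since $\mu(T)=o(T)$, there is a sequence $T\to\infty$ along which $\limsup\,(\mu(T)-\mu(T-\tau))\le0$. Lemma B.2 and Fatou's lemma give
$$\int_0^\tau\mathbb EQ(u(s),e^{-R})\,ds\le C\tau^{1/3}.$$
Choose $s\in[\tau/2,\tau]$ with $\mathbb EQ(u(s),e^{-R})\le C\tau^{-2/3}$.

Take $\delta$ from Lemma D.2, $\kappa$ from Lemma D.3, and $\eta=\kappa/6$. Use (D.3) on the event $\{u(s)\in\mathcal G(\delta,\eta)\}$ and the Cauchy–Schwarz inequality on its complement. This gives
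$$\mathbb Eu(s,0)^{1+p}\le C\tau^{-2/3-\kappa/2}+C\tau^{-1}.$$
Finally, $s\le t$ and $a\ge\frac1{24}$, so Lemma A.3 gives
$$m(t)\le m(s)\le24\,\mathbb Eu(s,0)^{1+p}.$$
The upper bound in (2.6) follows for any $\varepsilon_0<\min\{\kappa/2,1/3\}$. This completes the proof of Theorem 2.3. ∎
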